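\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{rema}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}
\newtheorem{cons}[subsubsection]{Construction}
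\numberwithin{equation}{section}

\begin{document}

\title[The minimal slope conjecture modulo $p^n$]{Semistable lattices in $F$-isocrystals and the minimal slope conjecture modulo $p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety over an algebraically closed field of characteristic $p$. By work of Ambrosi--D'Addezio, Tsuzuki and D'Addezio, an irreducible overconvergent $F$-isocrystal on $X$ is determined by its part of minimal slope. We prove the corresponding statement for congruences. Given two overconvergent $F$-isocrystals with non-negative slopes, every morphism modulo $p^n$ between their unit-root Galois representations extends to semistable lattices in the isocrystals, up to an explicit power of $p$. If the total rank is $r$ and the base is a curve of Euler characteristic $-\chi<0$ with unipotent local monodromy, this power is at most $(r^2\chi)^{16r}$, and it is $1$ when $p>\binom{r-1}{2}\chi$. The last condition is optimal for $r=3$, and polynomial growth in $\chi$ cannot be avoided. The main ingredient is an effective form of Langton's theorem. As an application, we recover the group schemes $A[p^n]$ of suitable abelian varieties from their geometric points.
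\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Minimal slopes and congruences}\label{intro:ss}
Let $X$ be a smooth connected variety over a perfect field $k$ of characteristic $p$. On a dense open subset, an overconvergent $F$-isocrystal on $X$ has a slope filtration, whose steps are usually only convergent. Kedlaya's minimal slope conjecture, which comes from \cite[Remark 5.14]{Ked22}, says that an irreducible overconvergent $F$-isocrystal is determined by the first step. Ambrosi and D'Addezio proved the first case \cite[Theorem 1.1.1]{AD22}: over a finite field, if a subobject of minimal slope has a trivial quotient, then the isocrystal has rank $1$. Tsuzuki treated curves and varieties over finite fields \cite{Tsu23}. D'Addezio then proved the whole conjecture, together with Crew's parabolicity conjecture \cite{DA23}; see \cite{DA26} for a survey.

These are statements up to isogeny, and they give no control on isocrystals whose parts of minimal slope are only congruent modulo $p^n$. In this paper we prove an integral statement, with an error term that depends only on the rank and on the geometry of the base.

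From now on $k$ is algebraically closed. Let $K$ be the function field of $X$ and $\Gamma=\Gal(K^{\mathrm{sep}}/K)$. Our $F$-isocrystals have coefficients in a finite extension $E$ of $\Qp$ with uniformiser $\pi$. Let $\calM^\dagger$ be an overconvergent $F$-isocrystal whose generic fibre $\calM$ has non-negative slopes. After enlarging $E$ and twisting, one can always arrange that the minimal slope is $0$. The slope $0$ part $\calU\subseteq\calM$ corresponds to an $E$-linear representation $V$ of $\Gamma$, and a $\Gamma$-stable lattice $T\subseteq V$ corresponds to a unit-root $F$-crystal $\D(T)\subseteq\calU$.

To speak of congruences we need lattices in $\calM$, that is, crystals with isocrystal $\calM$. They have to be normalised, since all the Frobenius pullbacks of a lattice are again lattices. By Kedlaya's semistable reduction theorem, $\calM^\dagger$ acquires a logarithmic extension with nilpotent residues on a smooth projective pair $(Y,Z)$, which we call a \emph{model} (Definition \ref{model:d}). A lattice $M$ then defines a sheaf $M/\pi M$ on $Y$ with a logarithmic connection. We call $M$ \emph{semistable} or \emph{stable} if this connection is. A model also comes with an integer $\chi\geq0$, which for a curve is
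$$\chi=\max\{0,\ 2g(Y)-2+|Z|\}.$$
If $X$ is a curve and the local monodromy is unipotent, one can take for $Y$ the compactification of $X$. For $r\geq 1$ we put
\begin{equation}\label{c:eq}
c(r):=\begin{cases}0&\text{if }p>\binom{r-1}{2}\chi,\\[2pt]
16(r-1)\lfloor\log_p(r^2\chi)\rfloor&\text{otherwise.}\end{cases}
\end{equation}

\begin{theo}[Theorem \ref{main:t}]\label{i-main:t}
Let $\calM_1^\dagger$ and $\calM_2^\dagger$ be overconvergent $F$-isocrystals on $X$ with non-negative slopes and of total rank $r$. Fix a common model and put $c=c(r)$. Let $T_i\subseteq V_i$ be $\Gamma$-stable lattices and let $\alpha:T_1/\pi^n\to T_2/\pi^n$ be a $\Gamma$-equivariant map. There exist semistable lattices $M_i\subseteq\calM_i$ with
$$\D(T_i)\subseteq M_i\cap\calU_i\subseteq p^{-c}\D(T_i)$$
and a morphism $\beta:M_1/\pi^n\to M_2/\pi^n$ compatible with $\alpha$. The Frobenius multiplied by $p^c$ preserves the $M_i$ and commutes with $\beta$.
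\end{theo}

The morphism $\beta$ is horizontal and is defined on $Y$ outside codimension $2$, hence everywhere on a curve. No irreducibility is assumed. The constant $c$ is independent of $n$, of $E$, of the lattices $T_i$ and of the slopes.

The statement is simplest when $p>\binom{r-1}{2}\chi$ and the $\calM_i$ have stable lattices. In this case the non-zero representations $T_i/\pi$ are irreducible, and a congruence modulo $\pi^n$ between them is equivalent to a congruence modulo $\pi^n$ between the whole $F$-crystals (Corollaries \ref{stable:c} and \ref{irr:c}). The case of Theorem \ref{i-main:t} where $\calM_2$ is trivial is the integral form of the theorem of Ambrosi--D'Addezio (Corollary \ref{trivial:c}).

The result is analogous to what is known for finite flat group schemes in mixed characteristic. There, morphisms of generic fibres extend when the ramification index is less than $p-1$ \cite{Ray74}, and in general they extend up to a bounded power of $p$ (see \cite{VZ12}).

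\subsection{Semistable hulls}
The central result of \cite{DA23} is that passing from a convergent subobject to its \emph{$\dagger$-hull}, the smallest overconvergent subobject containing it, does not change the part of minimal slope \cite[Theorem 1.2.2]{DA23}. We deduce Theorem \ref{i-main:t} from an integral version of this fact. Every lattice $L$ is contained in a smallest semistable lattice $\overline L$, its \emph{semistable hull}.

\begin{theo}[Theorem \ref{hull:t}]\label{i-hull:t}
Suppose that $\calM$ has rank $r$ and that $L\subseteq \calM$ is a lattice preserved by Frobenius. Then $\overline L\cap\calU\subseteq p^{-c(r)}(L\cap\calU)$.
\end{theo}

The proof does not use \cite{AD22}, \cite{Tsu23} or \cite{DA23}. On passing to the limit one recovers the theorem on $\dagger$-hulls (Corollary \ref{limit:c}), from which the two conjectures above are deduced in \cite{DA23}.

We construct $\overline L$ by Langton's elementary modifications. As long as the reduction of the lattice is very unstable, Frobenius kills the destabilising subsheaf, and the modification does not change the unit-root part. One reaches in this way a lattice whose horizontal subsheaves have degree at most $r^2\chi$. The saturated ones have degree divisible by $p$, which settles the case of large $p$. For the other primes we need the following estimate.

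\begin{prop}[Proposition \ref{langton:p}]\label{i-langton:p}
Let $M$ be a lattice of rank $r$ and let $m\geq 0$. If the horizontal subsheaves of $M/\pi M$ have degree less than $p^{m+1}$, then $\overline M\subseteq p^{-16m(r-1)}M$.
\end{prop}

If $M$ and $\overline M$ were further apart, there would be room between them for two lattices which are $m$-fold Frobenius pullbacks. Comparing these two would produce a degree that is positive, less than $p^{m+1}$ and divisible by $p^{m+1}$.

\begin{rema}
Langton's method \cite{Lan75} was extended to connections by Langer \cite{Lan14} and to crystals by Esnault--Shiho \cite[Proposition 4.1]{ES18}. Lemma \ref{antecedent:l} is the classical construction of Frobenius antecedents (see \cite[Chapter 10]{Ked10}), and Lemma \ref{between:l} is in the spirit of the bounds of Dwork--Robba \cite{DR80}. The bound on Harder--Narasimhan gaps in Lemma \ref{frobenius:l} is a standard argument (see \cite{SB98}). Dividing by a destabilising subsheaf on which Frobenius is nilpotent is an idea used for abelian varieties by R\"ossler \cite{Ros20} and Yuan \cite{Yua21}.
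\end{rema}

\subsection{Optimality}
Both the condition on $p$ and the logarithm in \eqref{c:eq} are necessary.

\begin{prop}[Propositions \ref{sharp:p} and \ref{igusa:p}]\label{i-sharp:p}\
\begin{itemize}
\item[(i)] For every prime $p$ there is an example on $\PP^1$ with $r=3$ and $\chi=p$ in which the conclusion of Theorem \ref{i-main:t} fails for $c=0$.
\item[(ii)] Let $p\geq5$, $1\leq l<p$ and $r=\binom{l+2}{2}$. There are examples of rank $r$ on curves, with $\chi$ arbitrarily large, in which the power $p^{c(r)}$ of Theorem \ref{i-hull:t} cannot be replaced by one smaller than $\chi^{l/2}$.
\end{itemize}
\end{prop}

There is never an error for $r\leq2$, and for $r=3$ the condition $p>\chi$ is sharp. For fixed $r\geq 3$ and $p\geq 5$, the order of growth $\log_p\chi$ is the right one. We have not determined the best dependence on $r$: the optimal exponent of $\chi$ has order at least $\sqrt r$ and at most $r$.

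\subsection{Torsion subgroups of abelian varieties}
For an abelian variety $A$ over $K$, the Galois module $A[p^n](\overline K)$ records only the \'etale quotient of $A[p^n]$. When the Dieudonn\'e crystal is stable, it determines the whole group scheme at a slightly lower level.

\begin{theo}[Theorem \ref{abelian:t}]
Let $A_1$ and $A_2$ be abelian schemes over $X$ of relative dimensions $g_1$ and $g_2$, whose Dieudonn\'e crystals are stable on a common model. Suppose that $n':=n-2c(2g_1+2g_2)-1$ is positive. If there is a $\Gamma$-equivariant map $A_1[p^n](\overline K)\to A_2[p^n](\overline K)$ of order $p^n$, then $A_1[p^{n'}]\simeq A_2[p^{n'}]$ as group schemes over $K$.
\end{theo}

On a curve, the hypothesis of stability holds for every elliptic curve whose $j$-invariant is not a $p$-th power (Example \ref{elliptic:e}).

\subsection{Organization of the paper}
Section \ref{lattices:s} is about lattices and their degrees, and ends with Proposition \ref{i-langton:p}. Section \ref{main:s} contains the proofs of Theorems \ref{i-hull:t} and \ref{i-main:t} and their corollaries. The application and the two examples are in Section \ref{abelian:s}.

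\subsection{Notation}
We write $W$ for the Witt vectors of $k$, $d$ for the dimension of $X$, $e$ for the ramification index of $E$ and $F$ for the absolute Frobenius. Slopes of $F$-isocrystals are normalised so that $p$ has valuation $1$. The degree of a coherent sheaf $P$ on a polarised variety $(Y,\calO_Y(1))$ is the integer $c_1(P)\cdot\calO_Y(1)^{d-1}$, and $\mu(P)$ is the degree divided by the rank.

\section{Lattices in overconvergent \texorpdfstring{$F$}{F}-isocrystals}\label{lattices:s}

\subsection{Review of lattices and models}
Let $\Lambda_0$ be a Cohen ring of $K$ over $W$. Choose units $t_1,\dots,t_d\in\Lambda_0$ lifting a $p$-basis, let $\sigma$ be the Frobenius lift with $\sigma(t_i)=t_i^p$, and put $\theta_i=t_i\partial/\partial t_i$. We extend $\sigma$ and the $\theta_i$ to $\Lambda:=\Lambda_0\otimes_{\Zp}\calO_E$ by $\calO_E$-linearity. The ring $\Lambda$ is a product of complete discrete valuation rings with uniformiser $\pi$ and residue field $K$, which $\sigma$ permutes cyclically. The corresponding summands of a $\Lambda$-module are its \emph{components}. There is only one component when $E=\Qp$.

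Let $\calM^\dagger$ be an $E$-linear overconvergent $F$-isocrystal of rank $r$ on $X$. Its generic fibre $\calM$ is a free $\Lambda[1/p]$-module of rank $r$. It has a connection, given by commuting operators $\theta_i$, and a $\sigma$-linear map $\varphi$ with bijective linearisation, such that $\theta_i\varphi=p\varphi\theta_i$.

\begin{defi}
A \emph{prelattice} in $\calM$, or in a component of $\calM$, is a finitely generated $\Lambda$-submodule which spans it. A \emph{lattice} is a prelattice preserved by the $\theta_i$. An \emph{$F$-lattice} is a lattice in $\calM$ preserved by $\varphi$. For a prelattice $M$, we write $\Phi(M)$ for the $\Lambda$-span of $\varphi(M)$.
\end{defi}

Lattices are the crystals over $\mathrm{Spec}(K)$ with isocrystal $\calM$, and in particular they exist. They are closed under finite sums, finite intersections and $\Phi$.

\subsubsection{}\label{unit:ss}
Let $\D$ be the exact equivalence between continuous representations of $\Gamma$ on finitely generated $\calO_E$-modules and \'etale $\varphi$-modules over $\Lambda$ \cite[A.1.2]{Fon90}. An \'etale $\varphi$-module has a unique compatible connection. Suppose that $\calM$ has non-negative slopes, and let $\calU$ and $V$ be as in \S\ref{intro:ss}. If $L$ is an $F$-lattice, then $\Phi(L\cap\calU)=L\cap\calU$, because $\calU$ has slope $0$. Hence $L\cap\calU=\D(T)$ for a $\Gamma$-stable lattice $T\subseteq V$.

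Every $T$ arises in this way. Indeed, for a lattice $M$ the sum $L_0=\sum_{j\geq0}\Phi^j(M)$ is bounded, by the Dieudonn\'e--Manin theorem, so it is an $F$-lattice. One can then take $L=\D(T)+p^aL_0$ with $a$ large.

\begin{defi}\label{model:d}
A \emph{model} of $\calM^\dagger$ consists of a smooth connected projective variety $Y$, a simple normal crossing divisor $Z$, a very ample line bundle $\calO_Y(1)$, and a dominant generically \'etale morphism from a dense open subset of $Y\setminus Z$ to $X$. We require that the pullback of $\calM^\dagger$ extends to a locally free convergent logarithmic $F$-isocrystal on $(Y,Z)$ with nilpotent residues.

Let $\xi_1,\dots,\xi_d$ be a basis of the $k$-derivations of $K$. Each $\xi_j$ is a rational vector field on $Y$, so it defines a map $\Omega^1_Y(\log Z)\to\calO_Y(D_j)$ for some divisor $D_j$. We let $\chi\geq0$ be any integer such that, for some choice of the $\xi_j$ and $D_j$, we have $\deg D_j\leq\chi$ for all $j$.
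\end{defi}

Every overconvergent $F$-isocrystal has a model \cite[Theorem 2.4.4]{Ked11}. On a curve one can take $\calO_Y(D_1)\simeq\Omega^1_Y(\log Z)$, which gives the value of $\chi$ in the introduction. We fix a model from now on.

\subsection{Degrees and semistability}

\begin{cons}
By a \emph{chart} we mean a smooth $p$-adically complete $W$-algebra $R$ lifting a non-empty affine open subset of $Y$, with \'etale coordinates adapted to $Z$. Let $\widehat R$ be the completion of $R_{(p)}$. The logarithmic extension gives a finite projective $R[1/p]$-module $\calM(R)$. A lattice $M$, being a crystal, pulls back to a lattice $M(\widehat R)$ in $\calM(R)\otimes_R\widehat R$. We put
$$M(R):=\calM(R)\cap M(\widehat R).$$
Since $R[1/p]\cap\widehat R=R$, this is a finite $R$-module. It spans $M(\widehat R)$ and it is preserved by the logarithmic connection. Its formation commutes with finite intersections, with multiplication by $\pi$ and with passage to smaller charts.

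Let $\pi M\subseteq M'\subseteq M$ be lattices in one component. The module $M(R)/M'(R)$ embeds in $M(\widehat R)/M'(\widehat R)$, a $k(Y)$-vector space which does not depend on $R$. These modules therefore glue to a torsion-free coherent sheaf on $Y$ with a logarithmic connection. We denote it by $M/M'$. The residues are nilpotent, because $t\calM(R)\cap M(R)=tM(R)$ for a coordinate $t$. Since Frobenius lifts are finite and flat, we have
\begin{equation}\label{frob:eq}
\Phi(M\cap N)=\Phi(M)\cap\Phi(N),\qquad \Phi(M)/\Phi(M')\simeq F^*(M/M').
\end{equation}
\end{cons}

The generic fibre of $M/M'$ is defined over the subfield $K$ of $k(Y)$. \emph{We only consider subsheaves, quotients and morphisms whose generic fibres are defined over $K$.} A subsheaf is \emph{horizontal} if the connection preserves it. The saturated horizontal subsheaves of $M/\pi M$ are exactly the sheaves $M'/\pi M$.

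For lattices $M_1$ and $M_2$ in two isocrystals with a common model, a \emph{morphism} $M_1/\pi^n\to M_2/\pi^n$ is a horizontal $\Lambda$-linear map which sends $M_1(R)/\pi^n$ to $M_2(R)/\pi^n$ for all the charts outside a closed subset of $Y$ of codimension at least $2$.

\begin{lemm}\label{degree:l}
Let $\pi M\subseteq M'\subseteq M$ be lattices in one component. Then $\deg(M/\pi M)=0$, and $\deg(M/M')$ is divisible by $p$.
\end{lemm}
\begin{proof}
Both $M/\pi M$ and $M'/\pi M'$ have degree $\deg(M/M')+\deg(M'/\pi M)$. Any lattice $N\subseteq M$ is joined to $M$ by the chain $N+\pi^iM$, so $\deg(M/\pi M)$ depends only on the component. If there are $f$ components, then $\Phi^f(M)$ lies in the same one as $M$, and \eqref{frob:eq} gives $\deg(M/\pi M)=p^f\deg(M/\pi M)$. Thus the degree is $0$.

The line bundle $\det(M/M')$ has a connection without poles, because nilpotent residues have trace $0$. Restrict it to a smooth complete intersection curve for $\calO_Y(1)$ and choose a non-zero rational section $s$. The residue of $\nabla s/s$ at a point is the order of $s$ modulo $p$. The second assertion follows from the residue theorem.
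\end{proof}

\begin{defi}
A lattice $M$ in one component is \emph{semistable} if every horizontal subsheaf of $M/\pi M$ has degree $\leq0$. It is \emph{stable} if those of rank different from $0$ and $r$ have degree $<0$. A lattice in $\calM$ is semistable or stable if all its components are.
\end{defi}

If $M$ is semistable, then the horizontal quotients of $M/\pi M$ have degree $\geq0$.

\begin{lemm}\label{goursat:l}\
\begin{itemize}
\item[(i)] Let $S$ be a semistable lattice in $\calM_1\oplus\calM_2$, let $S_1$ be its projection to $\calM_1$ and let $S_2=S\cap\calM_2$. Then $S_1$ and $S_2$ are semistable, and $S(R)\to S_1(R)$ is surjective for the charts outside a closed subset of codimension at least $2$.
\item[(ii)] Sums and intersections of two semistable lattices in $\calM$ are semistable.
\item[(iii)] If $M$ is stable and $N$ is semistable in the same component, then $N=\pi^aM$ for some $a$.
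\end{itemize}
\end{lemm}
\begin{proof}
We work in one component. In (i), the sheaf $S_2/\pi S_2$ embeds in $S/\pi S$, so $S_2$ is semistable. The kernel of $S/\pi S\to S_1/\pi S_1$ contains $S_2/\pi S_2$ and has the same rank. Its degree is therefore $\geq 0$, and so it is $0$. The image has full rank and degree $0$, hence it equals $S_1/\pi S_1$ outside codimension $2$. This gives the surjectivity, by Nakayama's lemma. It also shows that a horizontal subsheaf of $S_1/\pi S_1$ has the same degree as its preimage, so that $S_1$ is semistable.

For (ii), apply (i) to the image of $M\oplus N$ under $(x,y)\mapsto(x+y,y)$. For (iii), rescale so that $N\subseteq M$ and $N\not\subseteq\pi M$. The image of $N/\pi N$ in $M/\pi M$ is non-zero and has degree $\geq0$. It thus has rank $r$, and $N=M$.
\end{proof}

For two lattices $M$ and $N$ in the same component, we put
$$G(M,N):=(M\cap N)/(\pi M\cap N)\subseteq M/\pi M.$$

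\begin{lemm}\label{G:l}\
\begin{itemize}
\item[(i)] We have $\deg G(M,N)=-\deg G(N,\pi M)$, and the two ranks add up to $r$.
\item[(ii)] If $M\cap N\subseteq N'\subseteq N+\pi M$, then $G(M,N)$ is a subsheaf of $G(M,N')$ of the same rank. In particular $\deg G(M,N)\leq\deg G(M,N')$.
\item[(iii)] The degree of $G(\Phi^m(M),\Phi^m(N))$ is divisible by $p^{m+1}$.
\end{itemize}
\end{lemm}
\begin{proof}
Part (i) follows from Lemma \ref{degree:l} and the exact sequence
$$0\to G(N,\pi M)\to(M\cap N)/\pi(M\cap N)\to G(M,N)\to0.$$
In (ii) we have $M\cap N\subseteq M\cap N'\subseteq(M\cap N)+\pi M$. The first inclusion gives the inclusion of sheaves and the second gives the equality of the generic fibres. Part (iii) follows from \eqref{frob:eq} and Lemma \ref{degree:l}.
\end{proof}

\subsection{Frobenius antecedents}
We now give a criterion for a lattice of the form $\Phi^m(C)$ to exist between two given lattices. This takes place entirely at the generic point.

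\begin{lemm}\label{antecedent:l}
If $A$ is a lattice, then $A_0:=\varphi^{-1}(A)$ is a prelattice preserved by the operators $p\theta_i$, and $\Phi(A_0)=A$.
\end{lemm}
\begin{proof}
We have $\calM=\bigoplus_It^I\varphi(\calM)$, where $I$ runs through $\{0,\dots,p-1\}^d$, and
$$\theta_i(t^I\varphi(x))=t^I\varphi((I_i+p\theta_i)x).$$
Since the $\theta_i$ preserve a lattice, the operators $\prod_i(1-\theta_i^{(p-1)p^n})$ converge, as $n\to\infty$, to the projection onto $\varphi(\calM)$. This projection therefore preserves $A$. As the $t_i$ are units, we get $A=\bigoplus_It^I\varphi(A_0)$. Hence $A_0$ is a prelattice and $\Phi(A_0)=A$. Finally, $\varphi(p\theta_ix)=\theta_i\varphi(x)$ lies in $A$ for every $x\in A_0$.
\end{proof}

Let $A$ and $B$ be prelattices in one component. There is a basis $v_1,\dots,v_r$ of $B$ such that $A$ is spanned by the $\pi^{d_i}v_i$, with $d_1\leq\dots\leq d_r$. We put $h_u(A,B):=d_1+\dots+d_u$. This is the least $\pi$-adic valuation of a determinant $\det(y_j(x_i))_{1\leq i,j\leq u}$ with $x_i\in A$ and $y_j\in B^\vee$.

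\begin{lemm}\label{between:l}
Let $A$ and $B$ be lattices in one component and let $m\geq0$. If $h_u(A,B)\geq em\,u(u-1)$ for $1\leq u\leq r$, then there is a lattice $C$ with $A\subseteq\Phi^m(C)\subseteq B$.
\end{lemm}
\begin{proof}
We argue by induction on $m$. For $m=0$, the inequality $h_1\geq0$ says that $A\subseteq B$.

Let $m\geq1$ and put $A_0=\varphi^{-1}(A)$ and $B_0=\varphi^{-1}(B)$. By Lemma \ref{antecedent:l}, we have $h_u(A_0,B_0)=h_u(A,B)$. Let $A_1$ be the smallest lattice containing $A_0$ and let $B_1$ be the largest lattice contained in $B_0$, so that $B_1^\vee$ is the smallest lattice containing $B_0^\vee$. It suffices to prove that
\begin{equation}\label{polygon:eq}
h_u(A_1,B_1)\geq e(m-1)\,u(u-1)
\end{equation}
for all $u$. Indeed, we then have $A_0\subseteq\Phi^{m-1}(C)\subseteq B_0$ for some lattice $C$, and we apply $\Phi$.

Let $v_i$ and $d_i$ be as above for the pair $(A_1,B_1)$. The right-hand side of \eqref{polygon:eq} is convex in $u$, and both sides vanish at $u=0$. So we may assume that $u=r$ or $d_u<d_{u+1}$. The quotient
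$$A_1/\big(\pi A_1+(A_1\cap\pi^{d_u+1}B_1)\big)$$
is a $K$-vector space with connection, with basis $\pi^{d_1}v_1,\dots,\pi^{d_u}v_u$. It is generated by the image of $A_0$ under the $\theta_i$. The subspaces spanned by the derivatives of order $\leq j$ of the elements of $A_0$ are therefore non-zero, and they grow strictly with $j$ until they fill the quotient. These derivatives lie in $p^{-j}A_0$. Hence a basis of the quotient lifts to elements $x_1,\dots,x_u\in A_1$ with $x_i\in p^{1-i}A_0$.

In the same way, the quotient $B_1^\vee/(\pi B_1^\vee+(B_1^\vee\cap\pi^{d_u+1}A_1^\vee))$ has basis $v_1^\vee,\dots,v_u^\vee$, and some basis of it lifts to elements $y_1,\dots,y_u\in B_1^\vee$ with $y_j\in p^{1-j}B_0^\vee$.

Expand $\det(y_j(x_i))$ by the Cauchy--Binet formula. The term indexed by $\{1,\dots,u\}$ has valuation $d_1+\dots+d_u$, and the other terms have larger valuation. So the determinant has valuation $h_u(A_1,B_1)$. By the choice of the $x_i$ and $y_j$, this valuation is at least $h_u(A_0,B_0)-e\,u(u-1)$. This proves \eqref{polygon:eq}.
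\end{proof}

\subsection{The semistable hull}

\begin{lemm}\label{separation:l}
Let $M$ and $N$ be lattices in one component, with bases $(v_u)$ and $(\pi^{a_u}v_u)$ respectively. Put $w_u=\max(-a_u,a_u-1)$. Suppose that, for every $i$, the $i$-th smallest of the $w_u$ is at least $4em(i-1)$. Then there are
\begin{itemize}
\item a horizontal subsheaf $P$ of $M/\pi M$,
\item a horizontal quotient $P'$ of $(N/\pi N)/G(N,\pi M)$ of rank $\#\{u: a_u\leq0\}$,
\item an integer $\delta$ divisible by $p^{m+1}$,
\end{itemize}
such that $\deg P'\leq\delta\leq\deg P$.
\end{lemm}
\begin{proof}
The lattice $Q=\sum_{i\in\Z}(\pi^{-i}M\cap\pi^{i-1}N)$ has basis $\pi^{q_u}v_u$, where $q_u=\lfloor a_u/2\rfloor$. For each $u$, either $a_u\leq q_u\leq0$ or $0\leq q_u<a_u$. In each of the inclusions $M\cap Q\subseteq M+Q$ and $N\cap Q\subseteq N+\pi Q$, the two exponents of $\pi$ at $v_u$ differ by at least $\lfloor w_u/2\rfloor$. The $i$-th smallest difference is thus at least $2em(i-1)$, and Lemma \ref{between:l} applies to both pairs. We obtain lattices $C$ and $C'$, each the image of a lattice under $\Phi^m$, with
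$$M\cap Q\subseteq C\subseteq M+Q,\qquad N\cap Q\subseteq C'\subseteq N+\pi Q.$$
Comparing the exponents at each $v_u$, one finds
\begin{align*}
(M+Q)\cap N&=N\cap Q,& N+\pi Q&=N+\pi(M\cap Q),\\
(N+\pi Q)\cap\pi M&=\pi(M\cap Q),& M+Q&=M+(N\cap Q).
\end{align*}
The first line gives $C\cap N\subseteq C'\subseteq N+\pi C$. The second line gives
$$C'\cap\pi M\subseteq\pi C\subseteq\pi M+\pi C'\quad\text{and}\quad N\cap\pi M\subseteq\pi C\subseteq\pi M+\pi N.$$
By Lemma \ref{G:l}.(ii), we get three inclusions of sheaves of equal rank,
$$G(C,N)\subseteq G(C,C'),\quad G(C',\pi M)\subseteq G(C',\pi C),\quad G(N,\pi M)\subseteq G(N,\pi C).$$
The first two, combined with Lemma \ref{G:l}.(i), yield
\begin{align*}
-\deg G(N,\pi C)=\deg G(C,N)&\leq\deg G(C,C')\\
&=-\deg G(C',\pi C)\leq-\deg G(C',\pi M)=\deg G(M,C').
\end{align*}
Take $P=G(M,C')$, $P'=(N/\pi N)/G(N,\pi C)$ and $\delta=\deg G(C,C')$. The third inclusion shows that $P'$ is a quotient of the required kind, with the same rank as $G(M,N)$. The divisibility of $\delta$ is Lemma \ref{G:l}.(iii).
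\end{proof}

\begin{cons}[Langton's modification]\label{modification:c}
Let $M$ be a lattice in one component which is not semistable. The slopes of the non-zero horizontal subsheaves of $M/\pi M$ are bounded above and have bounded denominators. Choose one of them, $P=M'/\pi M$, of maximal slope $\nu>0$, and put $M^+:=\pi^{-1}M'$. Then $M\subsetneq M^+$ and $M^+/M\simeq P$.

By the maximality of $\nu$, a horizontal quotient of $P$ of rank $s\geq 0$ has degree at least $s\nu$. If $S$ is a semistable lattice containing $M$, the map $P\to S/\pi S$ is therefore zero, and so $M^+\subseteq S$.
\end{cons}

\begin{prop}\label{langton:p}
Every lattice $M$ is contained in a smallest semistable lattice $\overline M$. If $m\geq0$ and the horizontal subsheaves of each component of $M/\pi M$ have degree less than $p^{m+1}$, then $\overline M\subseteq p^{-16m(r-1)}M$.
\end{prop}
\begin{proof}
We work in one component. The hypothesis always holds for $m$ large. Let $M=N_0\subsetneq N_1\subsetneq\dots\subsetneq N_n=N$ be any sequence of modifications as in Construction \ref{modification:c}. It is enough to show that $N\subseteq p^{-16m(r-1)}M$. The process then stops, and it stops at a semistable lattice contained in every semistable lattice which contains $M$.

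The subsheaves $G(N,N_i)$ induce a filtration of $(N/\pi N)/G(N,M)$ whose graded pieces are horizontal quotients of the sheaves $N_{i+1}/N_i$. Consequently,
\begin{equation}\label{positive:eq}
\text{a horizontal quotient of $(N/\pi N)/G(N,M)$ of positive rank has positive degree.}
\end{equation}

Choose bases $(v_u)$ of $M$ and $(\pi^{-b_u}v_u)$ of $N$, and put $b=\max b_u$. Let $1\leq j\leq b$. We claim that the pair $(M,\pi^jN)$, for which $a_u=j-b_u$, does not satisfy the hypothesis of Lemma \ref{separation:l}. Suppose that it does. Multiplication by $\pi^{-j}$ identifies $G(\pi^jN,\pi M)$ with $G(N,\pi^{1-j}M)$, which contains $G(N,M)$. So the sheaf $P'$ of the lemma is a quotient of $(N/\pi N)/G(N,M)$, and it has positive rank because $j\leq b$. By \eqref{positive:eq} and the assumption on $M$, we get $0<\delta<p^{m+1}$, which is absurd.

The claim says that, for some $i$, at least $i$ of the $w_u$ are less than $\ell:=4em(i-1)$. Equivalently, the set $\{j-\ell,\dots,j+\ell-1\}$ contains $b_u$ for at least $i$ values of $u$. Hence every $j\in\{1,\dots,b\}$ lies in an interval of integers $J$ such that
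$$|J|\leq 8em\,\big(\#\{u:b_u\in J\}-1\big).$$
A minimal cover of $\{1,\dots,b\}$ by such intervals splits into two families of pairwise disjoint intervals. Each family has total length at most $8em(r-1)$. Therefore $b\leq16em(r-1)$.
\end{proof}

\section{The minimal slope conjecture modulo \texorpdfstring{$p^n$}{p\^{}n}}\label{main:s}

\subsection{Proof of the main theorem}
In this section all the $F$-isocrystals have non-negative slopes. We first show that Frobenius kills the most destabilising subsheaf, unless the instability is small.

\begin{lemm}\label{frobenius:l}
Let $L$ be an $F$-lattice which is not semistable. Among the non-zero horizontal subsheaves of all the components of $L/\pi L$, let $P$ have maximal slope $\nu$. If the map $F^*P\to L/\pi L$ induced by $\varphi$ is not zero, then
$$\nu\leq(r-2)\chi\quad\text{and}\quad p\leq\tbinom{r-1}{2}\chi.$$
\end{lemm}
\begin{proof}
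The subsheaf $P$ is saturated and $\nu>0$, so its rank $s$ is at most $r-1$. Let $P_1\subsetneq\dots\subsetneq P_l=P$ be the Harder--Narasimhan filtration of the underlying sheaf, formed with the subsheaves defined over $K$. Let $\mu_1>\dots>\mu_l$ be its slopes. For $i<l$, the subsheaf $P_i$ has slope greater than $\nu$, so it is not horizontal. One of the derivations $\xi_j$ of Definition \ref{model:d} thus induces a non-zero $\calO_Y$-linear map $P_i\to(P/P_i)(D_j)$. It follows that $\mu_i\leq\mu_{i+1}+\chi$. Averaging the slopes with their multiplicities, we get $\nu\leq\mu_l+(s-1)\chi/2$.

The map $F^*P\to L/\pi L$ lands in one component, and it is horizontal for the canonical connection on $F^*P$. By Cartier descent over $K$ \cite[Theorem 5.1]{Kat70}, its image is $F^*Q$ for a non-zero torsion-free quotient $Q$ of $P$. The image is horizontal, so $p\mu(Q)\leq\nu$. Since $\mu(Q)\geq\mu_l$, we obtain
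\begin{equation}\label{slopes:eq}
\nu-\frac{(s-1)\chi}{2}\leq\mu(Q)\leq\frac\nu p.
\end{equation}
As $p\geq2$, this gives $\nu\leq(s-1)\chi\leq(r-2)\chi$.

Suppose now that $\binom{r-1}{2}\chi\leq p-1$. By Lemma \ref{degree:l}, we have $s\nu=\deg P=pa$ for an integer $a\geq1$. Multiplying \eqref{slopes:eq} by $s$ gives $pa-(p-1)\leq s\mu(Q)\leq a$. Hence $a=1$ and $\mu(Q)=1/s$. Since $\deg Q$ is an integer, $Q$ has rank $s$, so $Q=P$. This contradicts $\mu(P)=p/s$.
\end{proof}

\begin{theo}\label{hull:t}
Let $\calM$ have rank $r$, let $L\subseteq\calM$ be an $F$-lattice and put $c=c(r)$. There is an $F$-lattice $L'$ such that
$$L\subseteq L'\subseteq\overline L\subseteq p^{-c}L'\quad\text{and}\quad L'\cap\calU=L\cap\calU.$$
In particular, $\overline L\cap\calU\subseteq p^{-c}(L\cap\calU)$ and $p^c\varphi(\overline L)\subseteq\overline L$.
\end{theo}
\begin{proof}
Choose $L'$ maximal among the $F$-lattices between $L$ and $\overline L$ which satisfy $L'\cap\calU=L\cap\calU$. Its semistable hull is $\overline L$. If $L'$ is semistable, we are done.

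Otherwise, choose $P$ as in Lemma \ref{frobenius:l} for $L'$, and let $L^+$ be obtained by modifying the corresponding component of $L'$ along $P$. We have $L'\subsetneq L^+\subseteq\overline L$. If the map $F^*P\to L'/\pi L'$ were zero, we would have $\varphi(L^+)\subseteq L'$. Then $L^+$ would be an $F$-lattice with
$$L^+\cap\calU=\Phi(L^+\cap\calU)\subseteq L'\cap\calU,$$
against the maximality of $L'$. So Lemma \ref{frobenius:l} applies. It shows that we are in the second case of \eqref{c:eq}, and that the horizontal subsheaves of each component of $L'/\pi L'$ have degree at most $r^2\chi$. We conclude by Proposition \ref{langton:p} with $m=\lfloor\log_p(r^2\chi)\rfloor$.
\end{proof}

\begin{defi}
Let $T\subseteq V$ be a $\Gamma$-stable lattice and let $c\geq0$. A lattice $M\subseteq\calM$ is \emph{$c$-adapted to $T$} if it is semistable, $\D(T)\subseteq M\cap\calU\subseteq p^{-c}\D(T)$, and $p^c\varphi(M)\subseteq M$.
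\end{defi}

By \S\ref{unit:ss} and Theorem \ref{hull:t}, every $T$ has a $c$-adapted lattice as soon as $c\geq c(r)$.

\begin{theo}\label{main:t}
Let $\calM_1^\dagger$ and $\calM_2^\dagger$ have a common model and total rank $r$, and put $c=c(r)$. Let $T_i\subseteq V_i$ be $\Gamma$-stable lattices and let $\alpha:T_1/\pi^n\to T_2/\pi^n$ be $\calO_E$-linear and $\Gamma$-equivariant. There exist lattices $M_i$, $c$-adapted to $T_i$, and a morphism $\beta:M_1/\pi^n\to M_2/\pi^n$ commuting with $p^c\varphi$, such that the following square commutes:
$$\begin{array}{ccc}
\D(T_1)/\pi^n&\xrightarrow{\ \D(\alpha)\ }&\D(T_2)/\pi^n\\
\downarrow&&\downarrow\\
M_1/\pi^n&\xrightarrow{\quad\beta\quad}&M_2/\pi^n.
\end{array}$$
\end{theo}
\begin{proof}
Consider the $\Gamma$-stable lattice
$$T_\alpha:=\{(x,y)\in T_1\oplus T_2: y\equiv\alpha(x)\bmod\pi^n\}.$$
It projects onto $T_1$, and $T_\alpha\cap V_2=\pi^nT_2$. Choose $S\subseteq\calM_1\oplus\calM_2$ $c$-adapted to $T_\alpha$, and $N_1\subseteq\calM_1$ $c$-adapted to $T_1$. By Lemma \ref{goursat:l}.(i), the lattice $M_2:=\pi^{-n}(S\cap\calM_2)$ is $c$-adapted to $T_2$. By Lemma \ref{goursat:l}.(ii), the lattice $S':=S\cap(N_1\oplus M_2)$ is again $c$-adapted to $T_\alpha$. Its projection $M_1$ to $\calM_1$ is semistable, is preserved by $p^c\varphi$, and lies between $\D(T_1)$ and $N_1$. So $M_1$ is $c$-adapted to $T_1$.

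We have $S'\subseteq M_1\oplus M_2$ and $S'\cap\calM_2=\pi^nM_2$. Hence $S'$ is the preimage of the graph of a horizontal map $\beta:M_1/\pi^n\to M_2/\pi^n$. This map is a morphism, because $S'(R)\to M_1(R)$ is surjective outside codimension $2$. It commutes with $p^c\varphi$ because $S'$ is preserved by $p^c\varphi$. The square commutes because $S'$ contains $\D(T_\alpha)$.
\end{proof}

\subsection{Some consequences}
We use below that every component of a non-zero \'etale $\varphi$-module is non-zero. We begin with the situation considered in \cite{AD22}.

\begin{coro}\label{trivial:c}
Let $\calM$ have rank $r$ and put $c=c(r+1)$. Suppose that a $\Gamma$-stable lattice in $V$ has the trivial representation $\calO_E/\pi^n$ as a quotient, with $n>ec$. Then there are a semistable lattice $M\subseteq\calM$ and a morphism $M/\pi^{n-ec}\to\Lambda/\pi^{n-ec}$ to the trivial crystal, surjective outside codimension $2$.
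\end{coro}
\begin{proof}
Apply Theorem \ref{main:t} with $\calM_2$ trivial and $T_2=\calO_E$, and put $M=M_1$. Since $\Lambda\subseteq M_2\subseteq p^{-c}\Lambda$, each component of $\beta$ is of the form $\pi^a\beta'$, with $a\leq ec$ and $\beta'$ non-zero modulo $\pi$. The image of $\beta'$ modulo $\pi$ is a non-zero subsheaf of $\calO_Y$ of degree $\geq0$. It is therefore $\calO_Y$ outside codimension $2$.
\end{proof}

\begin{coro}\label{stable:c}
Let $M_1$ and $M_2$ be stable $F$-lattices of total rank $r$, with $M_i\cap\calU_i=\D(T_i)\neq0$. Suppose that $n':=n-2e\,c(r)$ is positive. For every $\Gamma$-equivariant map $\alpha:T_1/\pi^n\to T_2/\pi^n$, the reduction of $\D(\alpha)$ modulo $\pi^{n'}$ extends uniquely to a morphism $M_1/\pi^{n'}\to M_2/\pi^{n'}$. This morphism commutes with $\varphi$, and it is an isomorphism if $\alpha\not\equiv0\bmod\pi$.
\end{coro}
\begin{proof}
Put $c=c(r)$ and let $S$ be $c$-adapted to $T_\alpha$. After intersecting with $M_1\oplus M_2$, we may assume that $S\subseteq M_1\oplus M_2$. We apply Lemma \ref{goursat:l}. The first projection of $S$ is semistable and contains $\D(T_1)$, so it is $M_1$. Each component of $S\cap\calM_2$ is $\pi^a$ times the one of $M_2$, and $a\geq n-ec$ because $S\cap\calU_2\subseteq p^{-c}\pi^n\D(T_2)$. Thus $S$ defines a morphism modulo $\pi^{n-ec}$ which extends $\D(\alpha)$ and commutes with $p^c\varphi$. Modulo $\pi^{n'}$ it commutes with $\varphi$.

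By stability, a component of a morphism which is non-zero modulo $\pi$ is an isomorphism outside codimension $2$. Hence every component of a morphism is a power of $\pi$ times an isomorphism, and it vanishes if it vanishes on $\D(T_1)$. This proves the uniqueness and the last assertion.
\end{proof}

When $c(r)=0$, the existence of a stable lattice implies the existence of a stable $F$-lattice, since $0$-adapted lattices are $F$-lattices.

\begin{coro}\label{irr:c}
Suppose that $\calM$ has rank $r$ and has a stable lattice. If $T'\subseteq T$ are $\Gamma$-stable lattices in $V$ with $T'\not\subseteq\pi T$, then $p^{2c(r)}T\subseteq T'$. In particular, if $p>\binom{r-1}{2}\chi$ and $V\neq0$, then $T/\pi T$ is irreducible.
\end{coro}
\begin{proof}
Put $c=c(r)$, and let $M$ and $M'$ be $c$-adapted to $T$ and $T'$. In each component we have $M'=\pi^aM$ for some $a$. The inclusion $\D(T')\subseteq\pi^ap^{-c}\D(T)$ forces $a\leq ec$. On the other hand, $\pi^a\D(T)\subseteq M'\cap\calU\subseteq p^{-c}\D(T')$.
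\end{proof}

We finally check that Theorem \ref{hull:t} contains the known rational statement.

\begin{coro}[D'Addezio]\label{limit:c}
Let $\calN\subseteq\calM$ be a sub-$F$-isocrystal of the generic fibre. There is an overconvergent subisocrystal of $\calM^\dagger$ whose generic fibre $\calS$ contains $\calN$ and satisfies $\calS\cap\calU=\calN\cap\calU$.
\end{coro}
\begin{proof}
Let $L$ be an $F$-lattice, let $L_n=(\calN\cap L)+\pi^nL$, and put $S_n=\overline{L_n}$ and $S_\infty=\bigcap_nS_n$. The subspace $\calS=S_\infty[1/p]$ contains $\calN$. The constant of Theorem \ref{hull:t} does not depend on $n$, so $\calS\cap\calU=\calN\cap\calU$. It remains to see that $\calS$ is overconvergent.

We have $\pi S_n\subseteq S_{n+1}\subseteq S_n$, and Lemma \ref{goursat:l}.(ii) gives $S_{n+1}=\pi S_n+S_{n+2}$. In each component, the torsion-free sheaf $S_n/S_{n+1}$ is a quotient of $S_n/\pi S_n$ and a subsheaf of $\pi^{-1}S_{n+1}/S_{n+1}$, so it has degree $0$. The maps $\pi:S_n/S_{n+1}\to S_{n+1}/S_{n+2}$ are generically surjective. For large $n$ they are thus injective, and bijective outside codimension $2$. The sheaves then form an increasing chain in their common reflexive hull. So the maps are isomorphisms for all $n\geq n_0$, for some $n_0$.

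It follows that $S_n(R)=S_{n+1}(R)+\pi^{n-n_0}S_{n_0}(R)$ on every chart. By completeness,
$$S_n(R)=\bigcap_jS_j(R)+\pi^{n-n_0}S_{n_0}(R),$$
and the same holds over $\Lambda$. Hence $\bigcap_jS_j(R)$ spans the pullback of $S_\infty$ to $\widehat R$. This means that the pullback of $\calS$ extends to a subisocrystal of the logarithmic isocrystal on $Y$, so it is overconvergent. It descends to a dense open subset of $X$ by finite \'etale descent \cite{Ete02}. Finally, a subobject of an overconvergent isocrystal extends from a dense open subset to $X$ \cite[Proposition 5.3.1]{Ked07}.
\end{proof}

\section{Abelian varieties and optimality}\label{abelian:s}

\subsection{Torsion subgroups}
In this subsection $E=\Qp$. The Dieudonn\'e isocrystal of an abelian scheme is overconvergent \cite[Th\'eor\`eme 7]{Ete02}. On a curve, if the reduction is semi-abelian, the Dieudonn\'e crystal has a logarithmic extension with nilpotent residues \cite[\S4]{KT03}.

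\begin{exam}\label{elliptic:e}
Let $X$ be a curve and let $H$ be the Dieudonn\'e crystal of an elliptic curve over $X$ with $j\notin K^p$. On a model, the Hodge bundle $\omega$ has positive degree, and $H/pH$ is an extension of $F^*\omega$ by the horizontal line bundle $F^*\omega^{-1}$. The Kodaira--Spencer map is non-zero, so the $p$-curvature is non-zero and nilpotent \cite[Theorem 3.2]{Kat72}. For $i<p$, it acts on the generic fibre of $\Sym^iH/p$ with a single Jordan block. The saturated horizontal subsheaves are therefore the steps of the filtration induced by $F^*\omega^{-1}$. The proper non-zero steps have negative degree, so $\Sym^iH$ is stable.
\end{exam}

\begin{theo}\label{abelian:t}
Let $G_1$ and $G_2$ be $p$-divisible groups over $X$ of total height $r$. Suppose that their Dieudonn\'e isocrystals are overconvergent, and that their Dieudonn\'e crystals are stable on a common model. Let $\alpha:G_1[p^n](\overline K)\to G_2[p^n](\overline K)$ be $\Gamma$-equivariant, with $n':=n-2c(r)-1>0$. Then the restriction of $\alpha$ to the $p^{n'}$-torsion comes from a homomorphism $G_1[p^{n'}]\to G_2[p^{n'}]$ of group schemes over $K$. It is an isomorphism if $p^{n-1}\alpha\neq0$.
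\end{theo}
\begin{proof}
We may assume that $\alpha\neq0$. Let $H_i$ be the contravariant Dieudonn\'e crystal of $G_i$. Its unit-root part corresponds to the dual of the Tate module of $G_i(\overline K)$. Corollary \ref{stable:c}, applied to the dual of $\alpha$, gives a morphism $\beta:H_2/p^{n'+1}\to H_1/p^{n'+1}$ which commutes with Frobenius. It is an isomorphism if $p^{n-1}\alpha\neq0$.

Lift $\beta$ to a linear map $H_2\to H_1$, and write $\mathsf F$ and $\mathsf V$ for the linearised Frobenius and Verschiebung. Composing the congruence $\mathsf F\circ\sigma^*\beta\equiv\beta\circ\mathsf F$ with $\mathsf V$ on both sides and dividing by $p$, we see that $\beta$ commutes with $\mathsf V$ modulo $p^{n'}$. The field $K$ has a $p$-basis, so the Dieudonn\'e functor is fully faithful on finite commutative $K$-group schemes of $p$-power order \cite[Th\'eor\`eme 4.1.1]{BM90}. This gives the homomorphism.
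\end{proof}

\subsection{Two examples}

\begin{prop}\label{sharp:p}
For every prime $p$ there is an overconvergent $F$-isocrystal $\calM_1^\dagger$ of rank $2$, with generic slopes $0$ and $1$ and with a model on $\PP^1$ for which $\chi=p$, such that the conclusion of Theorem \ref{main:t} fails for $\calM_2$ trivial of rank $1$, $n=1$ and $c=0$.
\end{prop}
\begin{proof}
Put $N=p+1$ and $E=\Qp(\mu_N)$, the unramified quadratic extension of $\Qp$. Over $X=\mathbb G_m\setminus\mu_N$, with coordinate $u$, consider the family of smooth projective curves
$$y^N=\frac{x(x-1)}{x-t},\qquad t=u^N.$$
Let $\calM_1^\dagger$ be the eigenspace of $H^1\otimes_{\Qp}E$ for a faithful character $\psi$ of $\mu_N$, to be fixed below. It has rank $2$, since the cover is totally ramified at four points.

\emph{The model.} Near $t=0$, $1$ and $\infty$, take the model of the $x$-line with two components which separates the branch points. The valuation of $x(x-1)/(x-t)$ along each component is divisible by $N$. At $t=0$ and $t=1$, two branch points with opposite exponents collide, so the cover is unramified over the node. At $t=\infty$ the node has thickness $N$. The normalisation of this model in the cover is therefore semistable in all cases.

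At $u=\infty$, the special fibre consists of the curves $y^N=-x(x-1)$ and $y^N=x^2/(x-1)$, which meet in at most two points. The group $\mu_N$ thus acts on the toric part of the Jacobian through $\{\pm1\}$. Since $N\geq3$, the residue of $\calM_1^\dagger$ at $\infty$ vanishes. We can take $Y=\PP^1$ and $Z=\{0\}\cup\mu_N$, which gives $\chi=p$. Both components at $\infty$ are quotients of the Fermat curve of degree $p+1$, which is supersingular. Hence both slopes of $\calM_1^\dagger$ at $\infty$ are $1/2$.

\emph{The unit-root character.} Let $q=p^{2f}$ and $a=(q-1)/N$, so that $q-1-a=pa$. Choose $\psi$ so that the multiplicative character of $\F_q$ which computes the traces of Frobenius reduces to $z\mapsto z^a$. The trace at a point of $X(\F_q)$ is then congruent modulo $p$ to
$$-\sum_{x\in\F_q}x^a(x-1)^a(x-t)^{pa}=(-1)^a\sum_i\binom ai\binom{pa}{i}t^i.$$
The equality holds because the summand has degree less than $2(q-1)$, so that only the coefficient of $x^{q-1}$ contributes. Now $a=(p-1)(1+p^2+\dots+p^{2f-2})$, so the non-zero digits of $a$ and $pa$ in base $p$ occupy disjoint positions. By Lucas' theorem only $i=0$ contributes, and the trace is $1$ modulo $p$.

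In particular $0$ is a slope. The characters $\psi$ and $\psi^{-1}=\psi^p$ are conjugate over $\Qp$, so Poincar\'e duality shows that the other slope is $1$. By Chebotarev's theorem, $\Gamma$ acts trivially on $T_1/p$. We obtain an equivariant isomorphism $\alpha:T_1/p\to\calO_E/p$.

\emph{Conclusion.} If the conclusion of Theorem \ref{main:t} held with $c=0$, there would be a semistable $F$-lattice $M_1$ and a morphism $M_1/p\to\Lambda/p$ commuting with $\varphi$ and non-zero on each component. By semistability, it would be surjective at every point of $\PP^1$. At $\infty$, Frobenius is nilpotent on the fibre of the source and bijective on the fibre of the target. This is a contradiction.
\end{proof}

\begin{prop}\label{igusa:p}
Let $p\geq5$, $1\leq l<p$ and $n\geq1$. There are an overconvergent $F$-isocrystal of rank $\binom{l+2}{2}$ with non-negative slopes, on a curve with $\chi=p^{2n-1}(p-1)$, and a $\Gamma$-stable lattice $T\subseteq V$, with the following property. If $M$ is a semistable lattice with $\D(T)\subseteq M\cap\calU\subseteq p^{-b}\D(T)$, then $b\geq nl$. In particular $p^b>\chi^{l/2}$.
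\end{prop}
\begin{proof}
Let $Y$ be the Igusa curve of level $p^n$ over the modular curve $X(3)$, and let $Z$ be its set of cusps. The value of $\chi$ is given by the genus formula of \cite[\S12.9]{KM85}. Let $H$ be the Dieudonn\'e crystal of the universal elliptic curve, and put $\calM=\bigoplus_{i=0}^l\Sym^iH[1/p]$. Then $V=\bigoplus_{i=0}^l\rho^i$ for a character $\rho$ with values in $1+p^n\Zp$. With $\gamma=1+p^n$, the lattice
$$T=\{(f(1),f(\gamma),\dots,f(\gamma^l)): f\in\Zp[x]\}\subseteq V$$
is therefore $\Gamma$-stable.

Let $M$ be a semistable lattice and let $M'$ be its projection to $\bigoplus_{i\geq1}\Sym^iH[1/p]$. By Lemma \ref{goursat:l} and Example \ref{elliptic:e}, the sheaf $M'/pM'$ is an iterated extension of the stable connections $\Sym^iH/p$ with $i\geq1$. So it has no non-zero horizontal map to $\calO_Y$. If the projection of $M$ to the trivial summand were larger than its intersection with that summand, Lemma \ref{goursat:l}.(i) would produce such a map. Hence the two coincide.

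If $M$ contains $\D(T)$, it contains $(1,\dots,1)$, and therefore also $(1,0,\dots,0)$. The assumption then gives $(p^b,0,\dots,0)\in T$. The corresponding polynomial $f$ is divisible in $\Zp[x]$ by $\prod_{i=1}^l(x-\gamma^i)$. Thus $p^b=f(1)$ is divisible by $p^{nl}$.
\end{proof}

\end{document}
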